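# Local times, level sets and Assouad dimension of Weierstrass functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $b\ge2$ be an integer, $1/b<\lambda<1$ and $\alpha=-\log_b\lambda$. We prove that the Weierstrass function $\sum\lambda^n\cos(2\pi b^nx)$ has a local time, which lies in $L^p$ for every finite $p$. Every level set has dimension at most $1-\alpha$, with equality at almost every level in the range, and the graph has Assouad dimension $2-\alpha$. This answers questions of Geman–Horowitz and of Fraser for every integer base. The results extend to arbitrary phases, and also to general analytic generators. We also prove that an analytic fat solenoidal attractor in Tsujii's family has an absolutely continuous SRB measure unless it is a single graph.

## 1. Introduction

Fix $b,\lambda,\alpha$ as above and consider
$$W(x)=\sum_{n\ge0}\lambda^n\phi(b^nx+\theta_n)$$
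in either of two cases:

- **(A)** $\phi$ is real analytic and $1$-periodic, all $\theta_n=0$, and $W$ is not real analytic.
- **(B)** $\phi(x)=\cos2\pi x$, and the phases $\theta_n$ are arbitrary.

The *occupation measure* $\mu_f$ of $f:[0,1]\to\mathbb R$ is the image of Lebesgue measure under $f$. Its density, when it exists, is the *local time* of $f$. The *Assouad dimension* $\dim_A E$ is the infimum of the $s$ for which, for some $C$ and all $0<r<R$, the part of $E$ in any $R$-ball can be covered by $C(R/r)^s$ balls of radius $r$.

### Previous results

*Hausdorff dimension.* Following Ledrappier [L] and Barański–Bárány–Romanowska [BBR], Shen [S] proved that the classical graph has Hausdorff dimension $2-\alpha$. Ren and Shen [RS] proved this in case (A). Recent preprints treat finitely smooth $\phi$ [P1] and non-integer $b$ [P2]. Hunt [Hu] treated almost every sequence of phases.

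*Local times.* Geman and Horowitz [GH] asked in 1980 whether functions such as Weierstrass's have local times. For the classical function this was recently proved for sufficiently large $b$, through Fourier decay [P3]. There are also results for prevalent generators [BKM].

*Assouad dimension.* Fraser [F, Question 17.11.1] asked for the Assouad dimension of the graph. Chrontsios-Garitsis [C] gave an upper bound smaller than $2$, and an upper bound smaller than $1$ for all level sets. Lower bounds in terms of level sets appear in [P4].

*Solenoidal attractors.* For $1/b<\gamma<1$, let
$$T(x,y)=(bx,\gamma y+\psi(x))\quad\text{on }\mathbb R/\mathbb Z\times\mathbb R.$$
Tsujii [T] proved that the SRB measure is absolutely continuous for generic $\psi$. Shen [S] proved this for the sine function, and for general $\psi$ when $\gamma$ is near $1$. Ren [R] computed the dimension of the measure for analytic $\psi$. Leclerc and Ren [LR] proved Fourier decay. They asked whether, for area-expanding analytic skew products, absolute continuity holds whenever the attractor is not a graph.

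### New results

**Theorem 1.** Assume (A) or (B). Let $f=W+g$ on $[0,1]$, where $g$ is Hölder continuous with some exponent greater than $\alpha$ (for example, $g=0$).

1. The function $f$ has a local time. It lies in $L^p$ for all $1\le p<\infty$ and is positive almost everywhere on $f([0,1])$.
2. For every $y$, $\dim_A f^{-1}(y)\le1-\alpha$. For Lebesgue almost every $y\in f([0,1])$, $\dim_H f^{-1}(y)=1-\alpha$.
3. The graph of $f$ has Assouad and Hausdorff dimension $2-\alpha$.

Taking $g$ linear bounds the slice of the graph of $W$ by every line. To my knowledge, even the Hausdorff dimension in case (B) is new.

**Theorem 2.** Let $\psi$ be real analytic and $1$-periodic, and let $1/b<\gamma<1$. Either $\psi(x)=\Theta(bx)-\gamma\Theta(x)$ for an analytic $1$-periodic $\Theta$, whose graph is then the attractor of $T$, or the SRB measure of $T$ is absolutely continuous with density in $L^2$.

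This answers the Leclerc–Ren question for Tsujii's family. We do not treat general skew products, non-integer $b$, or continuity of the local time.

### Method

The key idea of [S] is to control $W$ through transversality of the slopes $S(x,\mathbf u)$ of its unstable curves. The information is transferred to the graph by rescaling and a Marstrand-type estimate. We use transversality of the same slopes, in the higher-order form of [RS], but apply it to every invariant measure of positive entropy.

A variational argument then gives sharp counting bounds at every level (Sections 2–4). With time reversed, it shows that the tangency counts of Tsujii and Shen are subexponential. These uniform bounds give a power saving in the Marstrand estimate, which produces the local time (Section 5).

The variational step follows Furstenberg's construction of CP-chains [Fu]; compare Wu [W]. The entropy argument builds on Hochman [H]. For self-similar measures, counterparts of Theorem 3 below and of its entropy step are due to Shmerkin [Sh] and Jordan–Rapaport [JR]. The link between slices and Assouad dimension appears in [ABK].

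## 2. A counting theorem

Logarithms are to base $2$. Let $\mathcal A=\{0,\dots,b-1\}$, and let $\sigma$ be a homeomorphism of a compact metric space $\Omega$.

A *past* is a point $z=(\omega,u)$ of $\mathcal P=\Omega\times\mathcal A^{\mathbb N}$, and $\omega$ is its *environment*. For $i\in\mathcal A$ put $zi=(\sigma\omega,iu)$. For a word $w$, define $zw$ by applying its letters in order. The *shift* is the homeomorphism $(z,i\xi)\mapsto(zi,\xi)$ of $\Sigma=\mathcal P\times\mathcal A^{\mathbb N}$.

For $(z_0,\xi)\in\Sigma$ with $z_0=(\omega,u)$, write $X_k=\xi_k$ and $X_{1-k}=u_k$ for $k\ge1$. Put $X_m^n=X_m\cdots X_n$ and $z_k=z_0X_1^k$. For a shift-invariant probability measure, the chain rule in its two orders and martingale convergence give
$$h:=\lim_n\tfrac1nH(X_1^n\mid\omega)=H(X_1\mid z_0)=H(X_0\mid\omega,X_1^\infty).\tag{1}$$
Also $H(X_1^n\mid z_0)=nh$.

Let $0<\rho<1$. A *$\rho$-system* is a continuous function $Y:\Sigma\to\mathbb R$ such that, for all words $w$,
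$$Y(z,w\xi)=c(z,w)+\rho^{|w|}Y(zw,\xi),\tag{2}$$
where $c(z,w)$ does not depend on $\xi$. Let $E(n,\kappa)$ be the event that some $w\in\mathcal A^n\setminus\{X_1^n\}$ satisfies
$$|Y(z_0,wX_{n+1}^\infty)-Y(z_0,X_1^\infty)|\le\rho^{\kappa n}.$$
Call $Y$ *separated* if, for each ergodic invariant measure $\mathbb P$ with $h>0$, there is a positive integer $\kappa$ with $\mathbb P(E(n,\kappa))\to0$.

**Theorem 3.** Let $Y$ be a separated $\rho$-system and let $\varepsilon>0$. There is $C_\varepsilon$ such that, for every $z$, every $n$ and every interval $J$ of length $\rho^n$,
$$\#\{w\in\mathcal A^n:Y(z,w\xi)\in J\text{ for some }\xi\}\le C_\varepsilon2^{\varepsilon n}\max(1,b\rho)^n.$$

The proof uses Hochman's inverse theorem. Let $\mathcal D_j$ be the partition of $\mathbb R$ into dyadic intervals of length $2^{-j}$, and put
$$h_{j,m}(\mu)=\tfrac1mH(\mu,\mathcal D_{j+m}\mid\mathcal D_j)\in[0,1].$$
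Averaging the conclusion of [H, Theorem 2.7] over components gives the following statement.

**Inverse theorem.** For every $\varepsilon>0$ and $m\ge1$ there is $\delta\in(0,1)$ such that the following holds for all large $n$. If $\mu,\nu$ are probability measures on $[0,1]$ with $H(\mu*\nu,\mathcal D_n)<H(\mu,\mathcal D_n)+\delta n$, then all but at most $\varepsilon n$ indices $1\le j\le n$ satisfy $h_{j,m}(\mu)>1-\varepsilon$ or $h_{j,m}(\nu)<\varepsilon$.

### Proof of Theorem 3

An affine change of $Y$ preserves the hypotheses, so assume $0\le Y\le1$. Then $|c(z,i)|\le1$.

For a *state* $q=(z,y)\in\mathcal P\times\mathbb R$, put $qi=(zi,(y-c(z,i))/\rho)$. Let $K=\mathcal P\times[-B,B]$, where $B=2/(1-\rho)$. If $q\notin K$, then $qi\notin K$. Hence
$$\mathcal N_n=\max_{q\in K}\#\{w\in\mathcal A^n:qw\in K\}$$
is submultiplicative. It bounds the count in the theorem, as one sees by taking $y$ to be the right endpoint of $J$. Put
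$$s=\lim_n\tfrac1n\log \mathcal N_n=\inf_n\tfrac1n\log\mathcal N_n,\qquad a=\log(1/\rho).$$
We assume $s>0$ and must show that $s\le\log b-a$.

**Step 1. An invariant measure carried by large fibres.**

Choose a state $q$ attaining $\mathcal N_n$. Choose $w$ uniformly among the corresponding words and, independently, $k$ uniformly in $\{0,\dots,n-1\}$. Let $\pi_n$ be the law of $(qw_1\cdots w_k,w_{k+1})$ on $K\times\mathcal A$. Under $\pi_n$, the entropy of the digit given the state is at least
$$\frac1n\sum_{k<n}H(w_{k+1}\mid w_1\cdots w_k)=\frac{\log\mathcal N_n}n\ge s.$$

This conditional entropy is upper semicontinuous in the measure. Indeed, it is the infimum of the integrals of $-\log p(i\mid q)$ over continuous, strictly positive probability vectors $p(\cdot\mid q)$. So it is at least $s$ under a weak limit point $\pi$ of $(\pi_n)$. Under $\pi$ the states $q$ and $qi$ have the same law, because under $\pi_n$ their laws differ by $O(1/n)$.

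Thus $\pi$ defines a stationary Markov chain $q_k=(z_k,y_k)\in K$ with $q_{k+1}=q_kX_{k+1}$. Its ergodic components are Markov chains with the same transition probabilities. Choose one with $H(X_1\mid q_0)\ge s$.

Since $y_k$ is bounded, (2) gives $y_k=Y(z_k,X_{k+1}^\infty)$. We obtain an ergodic measure on $\Sigma$ which, by the Markov property, satisfies
$$H(X_1^n\mid z_0,y_0)\ge ns.\tag{3}$$
In particular $h\ge s>0$.

**Step 2. The entropy of $y_0$.**

Write $[R]_k=\lfloor\rho^{-k}R\rfloor$, and let $H_k(\mu)$ be the entropy of $[R]_k$ when $R$ has law $\mu$. Constants in $O(\cdot)$ depend only on $\rho$. We repeatedly use the fact that perturbing $R$ by $O(\rho^k)$, or translating it by a known amount, changes such entropies by $O(1)$.

For any conditioning $\mathcal G$, any $L\ge1$ and any $0\le n\le N$, telescoping gives
$$H([y_0]_N\mid\mathcal G)-H([y_0]_n\mid\mathcal G)=\frac1L\sum_{k=n}^{N-1}H([y_0]_{k+L}\mid[y_0]_k,\mathcal G)+O(L+N/L).\tag{4}$$

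Let $\eta_z$ be the law of $y_0$ given $z_0=z$, and put $e_L=\mathbb EH_L(\eta_{z_0})$. Given $z_k$, the variable $y_0$ is a known translate of $\rho^ky_k$. Apply (4) with $n=0$ and a fixed value of $z_0$, and condition the $k$th term further on $z_k$. This gives
$$H_N(\eta_{z_0})\ge\frac1L\,\mathbb E\Big[\sum_{k<N}H_L(\eta_{z_k})\,\Big|\,z_0\Big]-O(L+N/L).$$
Taking expectations shows that $\liminf e_N/N\ge e_L/L-O(1/L)$. Hence $\beta=\lim e_N/N\in[0,a]$ exists. The $L^1$ ergodic theorem, applied in the same inequality, shows that $\mathbb E(\beta-H_N(\eta_{z_0})/N)_+\to0$. Since the means converge to $\beta$,
$$H_N(\eta_{z_0})/N\to\beta\quad\text{in }L^1.\tag{5}$$

The pair $(z_0,X_1^n)$ determines $[y_0]_n$ up to two choices. So (3) gives $nh\ge e_n+ns-O(1)$, and therefore
$$s\le h-\beta\le\log b-\beta.\tag{6}$$
It remains to prove $\beta=a$. **Suppose that $\beta<a$.**

**Step 3. Entropy grows under convolution.**

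We claim that for each $\varepsilon>0$ there is $C_\varepsilon\ge1$ with the following property. For all large $L$, and every random probability measure $\nu$ on $[0,1]$ (depending on $z_0$ in any way),
$$\mathbb EH_L(\nu)\le\varepsilon L+C_\varepsilon\big(\mathbb EH_L(\nu*\eta_{z_0})-e_L\big).\tag{7}$$

Put $d=\beta/a<1$ and assume $\varepsilon<(1-d)/2$. Conditioning on $z_k$ with $k=\lceil j/a\rceil$ gives
$$h_{j,m}(\eta_{z_0})\ge\mathbb E\big[\tfrac1mH(\eta_{z_k},\mathcal D_m)\,\big|\, z_0\big]-O(1/m).$$
By (5), $\mathbb E(d-h_{j,m}(\eta_{z_0}))_+\to0$ as $m\to\infty$, uniformly in $j$. For fixed $m$, telescoping gives $\frac1n\sum_{j\le n}\mathbb Eh_{j,m}(\eta_{z_0})\to d$. We can therefore fix $m$ so that, for all large $n$,
$$\frac1n\sum_{j\le n}\mathbb E|h_{j,m}(\eta_{z_0})-d|<\varepsilon^3.$$
By Markov's inequality, outside an event $\mathcal B$ of probability at most $\varepsilon$, at most $\varepsilon n$ indices $j\le n$ have $h_{j,m}(\eta_{z_0})>1-\varepsilon$.

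Take $\delta$ from the inverse theorem, and put
$$\Gamma=H(\nu*\eta_{z_0},\mathcal D_n)-H(\eta_{z_0},\mathcal D_n).$$
By concavity of entropy, $\Gamma\ge-O(1)$. Outside $\mathcal B$, if $\Gamma<\delta n$, the inverse theorem gives
$$H(\nu,\mathcal D_n)=\sum_{j\le n}h_{j,m}(\nu)+O(m)\le4\varepsilon n$$
for large $n$. In all cases, then,
$$H(\nu,\mathcal D_n)\le4\varepsilon n+(n+1)1_{\mathcal B}+\tfrac2\delta(\Gamma+O(1)).$$
Take expectations, set $n=\lceil aL\rceil$, and rename $\varepsilon$. This proves (7).

**Step 4. Given the later digits, little entropy remains at fine scales.**

Take $\kappa$ from the separation hypothesis. Put $N=(\kappa+1)n$ and $V=X_{n+1}^{2N}$. We show that
$$H([y_0]_N\mid z_0,V)-H([y_0]_n\mid z_0,V)\le o(n).\tag{8}$$

Fix $\varepsilon$, and then $L$ as in (7). Let $n\ge L$ and $n+k_0\le k<N$, where $k_0$ will be large in terms of $L$ but independent of $n$. Let $Q$ and $R$ be the integer and fractional parts of $\rho^{-k}c(z_0,X_1^k)$, so that
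$$\rho^{-k}y_0=Q+R+y_k,\qquad [y_0]_k-Q\in\{0,1\}.$$
Let $\mathcal H$ be the $\sigma$-algebra generated by $z_0$, $X_{n+1}^k$ and $Q$. Let $\nu$ be the law of $R$ given $\mathcal H$. Both $\mathcal H$ and $R$ are determined by $z_k$.

In $y_k=Y(z_k,X_{k+1}^\infty)$, replace all digits other than $X_{n+1}^{k+L}$ by zeros, and call the result $y'$. It is a function of $(\omega,X_{n+1}^{k+L})$. By (2) and uniform continuity, $|y_k-y'|\le2\rho^L$ if $k_0$ is large.

The data $(z_0,V,Q)$ determine $y'$ and refine $\mathcal H$. Therefore
$$H([y_0]_{k+L}\mid[y_0]_k,z_0,V)\le H([R]_L\mid\mathcal H)+O(1)=\mathbb EH_L(\nu)+O(1).\tag{9}$$

Next, $R$ and $y'$ are nearly independent given $\mathcal H$. Their conditional mutual information satisfies
$$I(R;y'\mid\mathcal H)\le I(R;X_{k+1}^{k+L}\mid\mathcal H)\le H(X_{k+1}^{k+L}\mid\omega,X_{n+1}^k)-H(X_{k+1}^{k+L}\mid z_k).$$
By stationarity the right side depends only on $L$ and $k-n$. By martingale convergence it tends to $0$ as $k-n\to\infty$.

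Let $\eta'$ be the law of $y'$ given $\mathcal H$. By Pinsker's inequality, the expected total variation distance between the conditional law of $(R,y')$ and $\nu\times\eta'$ tends to $0$ as $k-n\to\infty$. The variable $[R+y']_L$ takes values in a fixed finite set. So, for $k_0$ large,
$$H([R+y']_L\mid\mathcal H)\ge\mathbb EH_L(\nu*\eta')-1.$$
Replacing $\eta'$ by the law of $y_k$ given $\mathcal H$ costs $O(1)$. That law is $\mathbb E[\eta_{z_k}\mid\mathcal H]$, so concavity gives
$$H([y_0]_{k+L}\mid[y_0]_k,z_0)\ge H([R+y']_L\mid\mathcal H)-O(1)\ge\mathbb EH_L(\nu*\eta_{z_k})-O(1).\tag{10}$$

By stationarity, (7) holds with $z_k$ in place of $z_0$. Combining it with (9) and (10),
$$H([y_0]_{k+L}\mid[y_0]_k,z_0,V)\le\varepsilon L+C_\varepsilon\big(H([y_0]_{k+L}\mid[y_0]_k,z_0)-e_L+O(1)\big).$$
Sum over $k$ and apply (4) on both sides. The $k_0$ omitted terms contribute an amount bounded independently of $n$. Hence the left side of (8), divided by $N$, has upper limit at most
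$$\varepsilon+C_\varepsilon\big(|\beta-e_L/L|+O(1/L)\big).$$
Letting $L\to\infty$ and then $\varepsilon\to0$ proves (8).

**Step 5. The contradiction.**

Put $U=X_1^n$. By (1),
$$H(U\mid z_0,V)=2Nh-H(V\mid z_0)\ge2Nh-H(V\mid\omega)=nh-o(n).$$
For large $n$, outside $E(n,\kappa)$, the word $U$ is the only $w\in\mathcal A^n$ with
$$|Y(z_0,wV00\cdots)-\rho^N[y_0]_N|\le2\rho^N.$$
Fano's inequality gives $H(U\mid[y_0]_N,z_0,V)=o(n)$. Hence $H([y_0]_N\mid z_0,V)\ge nh-o(n)$.

On the other hand, $H([y_0]_n\mid z_0,V)\le e_n=n\beta+o(n)$. So (8) gives $h\le\beta$. This contradicts (6), since $s>0$. Thus $\beta=a$, and the theorem follows. ∎

## 3. Transversality of the slopes

Let $\Omega$ be either $(\mathbb R/\mathbb Z)^{\mathbb Z}$ or the zero sequence alone, with $(\sigma\omega)_k=\omega_{k+1}$. Put
$$\tau_i(t)=\frac{t+i}b,\qquad\tau_w=\tau_{w_1}\circ\dots\circ\tau_{w_n},\qquad I_w=\tau_w[0,1],\qquad x(\xi)=\sum_k\xi_kb^{-k}.$$

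For a real analytic $1$-periodic $\chi$ and $0<\rho<1$, define Shen's slope functions, here with phases, by
$$S_{(\omega,u)}(t)=\sum_{j\ge1}\rho^j\chi\Big(\frac{t+u_1+bu_2+\dots+b^{j-1}u_j}{b^j}+\omega_{-j}\Big).$$
They are analytic on $\mathbb R$ and depend continuously on $(\omega,u)$ in $C^\infty[0,1]$. For $z=(\omega,u)$,
$$S_{zi}(t)=\rho\chi(\tau_it+\omega_0)+\rho S_z(\tau_it).\tag{11}$$
Consequently,
$$S_{zw}-\rho^{|w|}S_z\circ\tau_w\quad\text{depends only on }\omega\text{ and }w.\tag{12}$$

Let $\mathscr S$ be the compact family of differences $S_{(\omega,u)}-S_{(\omega,v)}$ with $u_1\ne v_1$. Our transversality condition is:

**(T)** No member of $\mathscr S$ vanishes identically.

**Lemma 4** (compare [RS]). Condition (T) holds in each of the following cases.

- (a) $\chi$ is a nonzero multiple of $\sin2\pi x$.
- (b) $\Omega=\{0\}$, and $c_m:=\sum_{j\ge0}\rho^j\hat\chi(b^jm)\ne0$ for some integer $m$ with $b\nmid m$.

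*Proof.* Each $S_z$ is an absolutely convergent series of exponentials, so it determines the coefficient of each frequency.

In (a), the coefficient of frequency $1/b$ is a fixed nonzero multiple of $e^{2\pi i(u_1/b+\omega_{-1})}$. Given $\omega$, this determines $u_1$.

In (b), for $k\ge1$ the coefficient of frequency $m/b^k$ is $\rho^kc_me^{2\pi imU_k/b^k}$, where $U_k=u_1+\dots+b^{k-1}u_k$. Define $V_k$ likewise from $v$. If the two slope functions coincide, then $b^k$ divides $m(U_k-V_k)$ for all $k$. If $u_1\ne v_1$, some prime power $p^e$ divides $b$ but not $u_1-v_1$, and hence divides no $U_k-V_k$. Then arbitrarily large powers of $p$ divide $m$, which is impossible. ∎

**Lemma 5.** Assume (T). There are $C,d$ with the following property. If $G$ is a member of $\mathscr S$, or any primitive of one, and $0<r\le1$, then $\{t\in[0,1]:|G(t)|\le r\}$ is covered by at most $C$ intervals of length $Cr^{1/d}$.

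*Proof.* Analyticity and compactness give $d$ and $c>0$ such that $\max_{0\le j<d}|D^{(j)}(t)|\ge2c$ for all $D\in\mathscr S$ and $t\in[0,1]$. The derivatives of $D$ up to order $d$ are uniformly bounded. So $[0,1]$ splits into boundedly many intervals, on each of which $|G^{(j)}|\ge c$ for some fixed $0\le j\le d$.

We may assume $r<c$. If $j=0$, the sublevel set misses that interval. If $j\ge1$, it has at most $2j+1$ components there by Rolle's theorem, and measure at most $C_j(r/c)^{1/j}$ by the standard van der Corput sublevel estimate. ∎

**Lemma 6.** Fix an ergodic measure on $\Sigma$ with $h>0$, and an integer $M>6(\log b)/h$. Let $\mathcal L_n$ be a random set of at most $b^{3n}$ words of length $Mn$.

- (a) If $\mathcal L_n$ is determined by $z_n$, then $\mathbb P(X_{n+1}^{n+Mn}\in\mathcal L_n)\to0$.
- (b) If $\mathcal L_n$ is determined by $(\omega,X_1^\infty)$, then $\mathbb P(X_{1-Mn}^0\in\mathcal L_n)\to0$.

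*Proof.* Let $p_n$ be the conditional probability of the word that actually occurs, given the stated data. By the chain rule, $-\log p_n$ is an ergodic sum of length $Mn$ for the shift or its inverse. Its summand has mean $h$ by (1). Hence $\mathbb P(p_n>2^{-Mnh/2})\to0$. The rest of the event has probability at most $b^{3n}2^{-Mnh/2}$, which tends to $0$. ∎

**Proposition 7.** Assume (T). For every $\varepsilon>0$, uniformly in $\omega$, $t\in[0,1]$, $n$ and intervals $J$ of length $\rho^n$,
$$\#\{w\in\mathcal A^n:S_{(\omega,wu)}(t)\in J\text{ for some }u\}\le C_\varepsilon2^{\varepsilon n}\max(1,b\rho)^n.$$

*Proof.* We use Section 2 with $\sigma^{-1}$ in place of $\sigma$, treating the digits of $t$ as the past. By (11),
$$Y((\omega,\xi),u)=S_{(\omega,u)}(x(\xi))$$
is a $\rho$-system. By Theorem 3, it suffices to show that it is separated.

Take an ergodic measure with $h>0$, and $M$ as in Lemma 6. Suppose that distinct $w,w'\in\mathcal A^n$ have a longest common prefix of length $j$. By (12),
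$$S_{(\omega,wu)}-S_{(\omega,w'u)}=\rho^jG\circ\tau_v,$$
where $G\in\mathscr S$ and $v$ is that prefix reversed. By Lemma 5, the set of $t\in[0,1]$ where this has modulus at most $\rho^{\kappa n}$ is covered by $C$ intervals of length $Cb^n\rho^{(\kappa-1)n/d}$. For a suitable $\kappa$, this length is below $b^{-Mn}$ for all large $n$.

Take the union over the pairs $w,w'$. Given the environment and the future digits, $E(n,\kappa)$ confines the first $Mn$ digits of $t$ to a list of $O(b^{2n})$ words. Lemma 6(b) gives $\mathbb P(E(n,\kappa))\to0$. ∎

### Proof of Theorem 2

Take $\Omega=\{0\}$, $\chi=\psi'$ and $\rho=\gamma/b$. Then $c_m=2\pi im\sum_{j\ge0}\gamma^j\hat\psi(b^jm)$.

Suppose that $c_m=0$ whenever $b\nmid m$. The coefficients $\hat\Theta(l)=\sum_{j\ge1}\gamma^{j-1}\hat\psi(b^jl)$ decay exponentially, so they define a real analytic $\Theta$. Comparing Fourier coefficients gives $\psi(x)=\Theta(bx)-\gamma\Theta(x)$.

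Otherwise (T) holds by Lemma 4. In the notation of [S], the derivative $S'(x,u)$ equals our $\gamma^{-1}S_{(0,u)}(x)$. Put
$$E_q=\max_{x\in[0,1),\,w\in\mathcal A^q}\#\{w'\in\mathcal A^q:|S'(x,wu)-S'(x,w'v)|\le\rho^q\text{ for some }u,v\}.$$
We use the Tsujii–Shen criterion: if $E_q<(b\gamma)^q$ for some $q$, then the SRB measure has an $L^2$ density. This is [S, Theorem 2.2] with constant weight, and with the indicator of tangency as testing function.

For fixed $x$ and $w$, the values $S'(x,wu)$ lie in an interval of length $O(\rho^q)$. Since $b\rho<1$, Proposition 7 gives $E_q\le C_\varepsilon2^{\varepsilon q}$ for every $\varepsilon>0$. As $b\gamma>1$, the criterion holds for large $q$. ∎

## 4. Uniform bounds for level sets

From now on, take $\chi=\phi'$ and $\rho=\gamma:=1/(b\lambda)=b^{\alpha-1}$ in the definition of $S_z$. Let $\Omega=\{0\}$ in case (A), and $\Omega=(\mathbb R/\mathbb Z)^{\mathbb Z}$ in case (B).

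Condition (T) holds in case (B) by Lemma 4(a). If it failed in case (A), Lemma 4(b) would give $\sum_{j\ge0}\lambda^{-j}\hat\phi(b^jm)=0$ whenever $b\nmid m$. For $l=b^km$ we would then have
$$\hat W(l)=\sum_{j=0}^k\lambda^{k-j}\hat\phi(b^jm)=-\sum_{j\ge1}\lambda^{-j}\hat\phi(b^jl).$$
This decays exponentially in $|l|$, so $W$ would be analytic. Thus (T) holds in both cases.

Since $b\gamma>1$, Proposition 7 implies that, for $u$ with independent uniform digits,
$$\mathbb P\big(S_{(\omega,u)}(t)\in J\big)\le C_\varepsilon|J|^{1-\varepsilon}\tag{13}$$
for all $\omega$, all $t\in[0,1]$ and all intervals $J$. Here and below $0<\varepsilon<1$.

For $z=(\omega,u)$, define
$$F_z(t)=\sum_{k\ge0}\lambda^k\phi(b^kt+\omega_k)+\int_0^tS_z.$$
In $F_z\circ\tau_i-\lambda F_{zi}$, the two series cancel except for the term $\phi(\tau_it+\omega_0)$. By (11) and $\lambda\gamma=1/b$, the whole difference has derivative zero. Hence
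$$F_z\circ\tau_w=\text{constant}+\lambda^{|w|}F_{zw}.\tag{14}$$

**Lemma 8.** The $\lambda$-system $Y(z,\xi)=F_z(x(\xi))$ is separated.

*Proof.* Take an ergodic measure with $h>0$, and $M$ as in Lemma 6. Write distinct words of length $n$ as $w=piv$ and $w'=p'i'v$, where $i\ne i'$ are digits. By (14),
$$F_z\circ\tau_w-F_z\circ\tau_{w'}=\lambda^{n-|v|}G\circ\tau_v,\qquad G=\text{constant}+F_{zpi}-F_{zp'i'}.$$
The pasts $zpi$ and $zp'i'$ have the same environment and different most recent digits. So $G$ is a primitive of a member of $\mathscr S$.

By Lemma 5, the set of $t$ where this difference has modulus at most $\lambda^{\kappa n}$ is covered by $C$ intervals of length $Cb^n\lambda^{(\kappa-1)n/d}$. For a suitable $\kappa$, this length is below $b^{-Mn}$ for all large $n$. Thus $E(n,\kappa)$ confines $X_{n+1}^{n+Mn}$ to a list of $O(b^{2n})$ words. The list is determined by $z_0$, and hence by $z_n$. Apply Lemma 6(a). ∎

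Fix $\alpha<\alpha'\le1$ and a large $\Lambda$. Let $\mathcal F$ be the family of functions $F_z+g$ on $[0,1]$, where $z\in\mathcal P$ and $g$ has $\alpha'$-Hölder seminorm at most $\Lambda$. The function in Theorem 1 belongs to such a family. All constants below are uniform over $\mathcal F$.

Put $\vartheta=b^{-(\alpha'-\alpha)}$, so that $\gamma\le\vartheta<1$. For $f=F_z+g\in\mathcal F$ and $|w|=n$, (14) gives
$$f_w:=\lambda^{-n}f\circ\tau_w=F_{zw}+g_w,\qquad [g_w]_{\alpha'}\le\Lambda\vartheta^n.\tag{15}$$
In particular $f_w\in\mathcal F$ and $|f(I_w)|\le C\lambda^n$.

**Proposition 9.** For every $f\in\mathcal F$, every $k\ge0$ and every interval $J$,
$$\#\{v\in\mathcal A^k:f(I_v)\cap J\ne\emptyset\}\le C_\varepsilon(1+|J|\lambda^{-k})(b\lambda)^k2^{\varepsilon k}.\tag{16}$$
Moreover, for every word $w$ of length $n\ge0$,
$$|\{x\in I_w:f(x)\in J\}|\le C_\varepsilon b^{-n}(|J|/\lambda^n)^{1-\varepsilon}.\tag{17}$$

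*Proof.* By Theorem 3 and Lemma 8, we can fix $L$ so large that, for every $z$, an interval of length $4\lambda^L$ meets $F_z(I_v)$ for at most $(b\lambda)^L2^{\varepsilon L}$ words $v\in\mathcal A^L$.

Fix $y$, and let $\mathcal W_n$ be the set of $w\in\mathcal A^n$ with $\operatorname{dist}(y,f(I_w))\le\lambda^n$. Every word of $\mathcal W_{n+L}$ extends a word of $\mathcal W_n$. Once $\Lambda\vartheta^n\le\lambda^L$, (15) shows that each word of $\mathcal W_n$ has at most $(b\lambda)^L2^{\varepsilon L}$ such extensions. Hence $\#\mathcal W_k\le C_\varepsilon(b\lambda)^k2^{\varepsilon k}$. Subdividing $J$ gives (16).

For (17), we may assume $0<|J|\le\lambda^n$. Apply (16) to $f_w$ and $\lambda^{-n}J$, with $\lambda^k\asymp|J|/\lambda^n$. Then multiply by $b^{-n-k}$ and rename $\varepsilon$. ∎

**The upper bound in Theorem 1(2).** Apply (16) to $f_w$, where $|w|=n$. It shows that $f^{-1}(y)\cap I_w$ is covered by $C_\varepsilon b^{(1-\alpha)k}2^{\varepsilon k}$ intervals of length $b^{-n-k}$. So $\dim_Af^{-1}(y)\le1-\alpha$.

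**Proof of Theorem 1(3).** Consider a square $I_w\times J$ of side $b^{-n}$, divided into columns of width $b^{-n-k}$. By (16) applied to $f_w$, the graph meets at most
$$C_\varepsilon(1+\gamma^n\lambda^{-k})(b\lambda)^k2^{\varepsilon k}$$
of these columns. In each column, it is covered by $C\min(b^k,(b\lambda)^{n+k})$ squares of side $b^{-n-k}$. Now
$$(1+\gamma^n\lambda^{-k})\min(b^k,(b\lambda)^{n+k})\le2b^k.$$
So $C_\varepsilon b^{(2-\alpha)k}2^{\varepsilon k}$ squares suffice, and the Assouad dimension is at most $2-\alpha$.

By (17), the lift of Lebesgue measure to the graph gives $I_w\times J$ mass at most $C_\varepsilon b^{-n(1+(1-\alpha)(1-\varepsilon))}$. By the mass distribution principle, the Hausdorff dimension is at least $2-\alpha$. Since $\dim_H\le\dim_A$, both equal $2-\alpha$. ∎

## 5. The local time

The loss of $\varepsilon$ in (17) must be offset by a power saving. Choose a Schwartz function $\Phi$ with $\hat\Phi=1$ on $[-\frac12,\frac12]$ and $\hat\Phi=0$ outside $[-1,1]$. Put
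$$\Phi_r=r^{-1}\Phi(\cdot/r),\qquad\Psi_r=\Phi_r-\Phi_{2r},\qquad\Delta(f,r)=\|\Psi_r*\mu_f\|_1.$$
Then $\hat\Psi_r$ is supported in $1/(4r)\le|\xi|\le1/r$. The quantity $\Delta(f,r)$ is bounded, and is unchanged when a constant is added to $f$. It also satisfies
$$|\Delta(f,r)-\Delta(\tilde f,r)|\le C\|f-\tilde f\|_\infty/r,\tag{18}$$
$$\Delta(f,\lambda^nr)\le b^{-n}\sum_{|w|=n}\Delta(f_w,r).\tag{19}$$
The first follows from $\|\Psi_r'\|_1\le C/r$. The second follows by splitting $[0,1]$ into the intervals $I_w$ and rescaling.

**Lemma 10.** There is $c_1>0$ such that $\mathbb E\,\Delta(F_{(\omega,u)},r)\le Cr^{c_1}$ for all $\omega$ and $0<r\le1$, where $u$ has independent uniform digits.

*Proof.* Choose $m\ge0$ so that, with $\delta=b^{-m/2}$,
$$r\asymp\gamma^m\delta=\delta^{3-2\alpha}.$$
Condition on $u_1,\dots,u_m$, and write $(\omega,u)=z'v$ with $v=u_m\cdots u_1$. The digits of $z'$ remain independent and uniform. By (12), and since $|I_v|=\delta^2$,
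$$F_{(\omega,u)}(t)=f_0(t)+\gamma^mZt+O(\gamma^m\delta^2),\qquad Z=S_{z'}(\tau_v0).$$
Here $f_0$ does not depend on the digits of $z'$. It differs from $F_{(\omega,u)}$ by a function with bounded Lipschitz constant, so $f_0\in\mathcal F$ for $\Lambda$ large.

Add to $Z$ an independent variable uniform on $[0,\delta^2]$. By (13), the sum has density at most $C_\varepsilon\delta^{-2\varepsilon}$, and it is supported in a fixed interval $[-C_0,C_0]$. Write $f^s(t)=f_0(t)+\gamma^mst$. By (18), the conditional expectation of $\Delta(F_{(\omega,u)},r)$ is at most
$$C\delta+C_\varepsilon\delta^{-2\varepsilon}\int_{-C_0}^{C_0}\Delta(f^s,r)\,ds.\tag{20}$$
The functions $f^s$ are uniformly bounded for $|s|\le C_0$. So Cauchy–Schwarz and the decay of $\Phi$ give
$$\Delta(f^s,r)\le C\|\Psi_r*\mu_{f^s}\|_2+Cr.\tag{21}$$

Put $G_\xi=1_{[0,1]}e^{-2\pi i\xi f_0}$, so that $\hat\mu_{f^s}(\xi)=\hat G_\xi(\xi\gamma^ms)$. On the support of $\hat\Psi_r$ we have $|\xi|\gamma^m\asymp1/\delta$. For such $\xi$, and a small constant $c>0$,
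$$\int_{-C_0}^{C_0}|\hat\mu_{f^s}(\xi)|^2ds\le C\delta\int_{|\zeta|\le C/\delta}|\hat G_\xi(\zeta)|^2d\zeta\le\frac C\delta\int_{-1}^1\Big|\int_x^{x+c\delta}G_\xi(t)\,dt\Big|^2dx.\tag{22}$$
The last step is Plancherel's theorem, since the Fourier transform of $1_{[0,c\delta]}$ has modulus at least $c\delta/2$ in the indicated range.

The inner integral in (22) is $\hat\nu_x(\xi)$, where $\nu_x$ is the image under $f_0$ of Lebesgue measure on $[x,x+c\delta]\cap[0,1]$. This measure has mass at most $\delta$. By (17) with $b^{-n}\asymp\delta$, it gives each interval of length $r$ mass at most $C_\varepsilon\delta^{1-\alpha}r^{1-\varepsilon}$. Plancherel's theorem again gives
$$\int_{|\xi|\le1/r}|\hat\nu_x(\xi)|^2d\xi\le\frac C{r^2}\int\nu_x([y,y+r/10])^2dy\le C_\varepsilon\delta^{2-\alpha}r^{-\varepsilon}.$$
Integrating (22) over the support of $\hat\Psi_r$, we obtain
$$\int_{-C_0}^{C_0}\|\Psi_r*\mu_{f^s}\|_2^2\,ds\le C_\varepsilon\delta^{1-\alpha}r^{-\varepsilon}.$$
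By (21), the expression (20) is therefore at most
$$C\delta+C_\varepsilon\delta^{-2\varepsilon}\big(\delta^{(1-\alpha)/2}r^{-\varepsilon/2}+r\big).$$
Since $r\asymp\delta^{3-2\alpha}$, taking $\varepsilon$ small proves the lemma. ∎

Rescaling turns this average bound into a bound for each function.

**Lemma 11.** There is $c_2>0$ such that $\Delta(f,r)\le Cr^{c_2}$ for all $f\in\mathcal F$ and $0<r\le1$.

*Proof.* Write $r=\lambda^nr'$ with $r'\le1$ and $r'\asymp\vartheta^{n/2}$. Let $f=F_z+g$. Let $z'$ have the same environment as $z$, and independent uniform digits. For $|w|=n$, (12) gives
$$\|F_{zw}-F_{z'w}\|_\infty\le C\gamma^n\le C\vartheta^n.$$
By (15), (18) and (19),
$$\Delta(f,r)\le b^{-n}\sum_{|w|=n}\mathbb E\,\Delta(F_{z'w},r')+C\vartheta^n/r'.$$
When $w$ is also uniform, $z'w$ has a fixed environment and independent uniform digits. By Lemma 10, the right side is at most $C\vartheta^{c_1n/2}+C\vartheta^{n/2}$. Since $r\asymp(\lambda\vartheta^{1/2})^n$, the lemma follows. ∎

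**Proof of Theorem 1(1).** By (17) with $n=0$, we have $\|\Psi_r*\mu_f\|_\infty\le C_\varepsilon r^{-\varepsilon}$. Interpolating with Lemma 11 gives
$$\|\Psi_r*\mu_f\|_p\le C_\varepsilon r^{c_2/p-\varepsilon}.$$
Take $\varepsilon<c_2/p$. The series
$$\mu_f=\Phi_1*\mu_f+\sum_{j\ge1}\Psi_{2^{-j}}*\mu_f$$
then converges in $L^p$. So $f$ has a local time $\ell$, and $\|\ell\|_p\le C_p$ uniformly over $\mathcal F$.

For $|w|=n$, let $\ell_w$ be the density of the image under $f$ of Lebesgue measure on $I_w$. The uniform $L^2$ bound, applied to $f_w$, gives
$$\int\ell_w=b^{-n},\qquad\int\ell_w^2\le Cb^{-2n}\lambda^{-n}.\tag{23}$$
By Cauchy–Schwarz, $\ell\ge\ell_w>0$ on a subset of $f(I_w)$ of measure at least $\lambda^n/C$.

For every $n$, each $y\in f([0,1])$ lies in some $f(I_w)$ with $|w|=n$, and this interval has length at most $C\lambda^n$. Hence $y$ is not a density point of $\{\ell=0\}$. By Lebesgue's density theorem, $\ell>0$ almost everywhere on $f([0,1])$. ∎

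**The lower bound in Theorem 1(2).** Disintegrate Lebesgue measure over $f$. By part (1), for Lebesgue almost every $y\in f([0,1])$ we obtain a probability measure $m_y$ on $f^{-1}(y)$ with $m_y(I_w)=\ell_w(y)/\ell(y)$ for all $w$. For $0<t<1-\alpha$, (23) gives
$$\int\sum_nb^{tn}\sum_{|w|=n}\ell_w(y)^2\,dy\le C\sum_nb^{(t-1+\alpha)n}<\infty.$$
So $\sum_nb^{tn}\sum_{|w|=n}m_y(I_w)^2$ is finite for almost every such $y$.

Points at distance at most $b^{-n}$ lie in equal or adjacent intervals $I_w$ with $|w|=n$. Hence this sum bounds the energy $\iint|x-x'|^{-t}\,dm_y(x)\,dm_y(x')$ up to a constant, and $\dim_Hf^{-1}(y)\ge t$. Letting $t\uparrow1-\alpha$ along a sequence completes the proof of Theorem 1. ∎
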